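\documentclass[12pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,stmaryrd,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ins}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Res}{Res}
\newcommand{\res}{\mathop{\rm res}}

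\title{Topological recursion on an arbitrary symplectic surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Topological recursion assigns free energies $F_g$ to a curve in a holomorphic symplectic surface equipped with a foliation. We construct them without a foliation, starting from a deformation quantization of the surface. A suitable quantization exists near every smooth compact curve, and globally on every projective K3 surface. The resulting functions on the space of curves are invariant under quantized symplectomorphisms and satisfy the holomorphic anomaly equation and the conifold gap condition. When the quantization comes from a foliation, they are the free energies of Chekhov, Eynard, and Orantin.

We also prove the converse of symplectic invariance: the free energies of a non-hyperelliptic curve determine its quantized formal neighborhood. The word ``quantized'' cannot be omitted, since we show by an example that $F_1$ does depend on the foliation.
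\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

We extend the free energies of topological recursion~\cite{EO07} to curves in an arbitrary holomorphic symplectic surface, and we determine what they are invariants of. In its usual form the recursion needs a distinguished function $x$, or at least the foliation by its level sets. We show that the free energies see this foliation only through a deformation quantization of the surface, and that they exist for quantizations that come from no foliation. For a non-hyperelliptic curve, the quantized surface can in turn be recovered along the curve from the free energies.

We first recall the setting and the question, then state the results, and finally explain where the method comes from.

\subsection{Topological recursion and symplectic invariance}

\subsubsection{Curves in symplectic surfaces}
Let $S$ be a complex surface with a holomorphic symplectic form $\Omega$, and let $\Sigma\subset S$ be a smooth compact connected curve of genus $\gamma$. The form $\Omega$ identifies the normal bundle of $\Sigma$ with the canonical bundle $K$. The deformations of $\Sigma$ in $S$ are unobstructed, by the $T^1$-lifting principle~\cite{Ran}, and form a manifold $\cM$ with tangent space $H^0(\Sigma,K)$; see also~\cite{KS,CNST}.

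For a contour $C$ we write $\Res_C=\frac1{2\pi\ii}\oint_C$. A \emph{marking} of $\Sigma$ is a symplectic basis $\fA_i,\fB_i$ of its first homology. It determines the Bergman kernel $B$ with vanishing $\fA$-periods, the holomorphic forms $\theta_i=\oint_{\fB_i}B$, and the period matrix $\tau$:
\[
\Res_{\fA_j}\theta_i=\delta_{ij},\qquad \oint_{\fB_j}\theta_i=2\pi\ii\,\tau_{ij}.
\]
There are local coordinates $a_i$ on $\cM$, the filling fractions, such that $\partial_i=\partial/\partial a_i$ corresponds to $\theta_i$. The prepotential $F_0$ is defined, up to an affine function, by $\partial_i\partial_jF_0=2\pi\ii\,\tau_{ij}$.

\subsubsection{Topological recursion}
A holomorphic foliation $\cF$ of $S$ singles out the \emph{adapted} local coordinates $(x,y)$, in which $\Omega=dy\wedge dx$ and the leaves are the level sets of $x$. They are unique up to the changes
\begin{equation}\label{eq:adapted}
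(x,y)\mapsto\bigl(f(x),\,y/f'(x)+e(x)\bigr).
\end{equation}
Suppose that $dx|_\Sigma$ has only simple zeros $q_j$, and let $\sigma_j$ be the deck transformation of $x$ near $q_j$. Starting from $\omega^{(0)}_1=y\,dx$ and $\omega^{(0)}_2=B$, topological recursion defines
\begin{multline}\label{eq:TR}
\omega^{(g)}_{n+1}(z_0,z_{\llbracket n\rrbracket})=\frac12\sum_j\res_{z=q_j}
\frac{\int_{\sigma_jz}^{z}B(z_0,\cdot)}{\omega^{(0)}_1(z)-\omega^{(0)}_1(\sigma_jz)}
\Bigl(\omega^{(g-1)}_{n+2}(z,\sigma_jz,z_{\llbracket n\rrbracket})\\
+\sum_{\substack{g_1+g_2=g,\ I_1\sqcup I_2=\llbracket n\rrbracket\\(g_i,|I_i|)\ne(0,0)}}
\omega^{(g_1)}_{|I_1|+1}(z,z_{I_1})\,\omega^{(g_2)}_{|I_2|+1}(\sigma_jz,z_{I_2})\Bigr),
\end{multline}
where $\llbracket n\rrbracket=\{1,\dots,n\}$. The free energies, as functions on $\cM$, are determined up to additive constants by
\begin{equation}\label{eq:periods}
\partial_{i_1}\cdots\partial_{i_n}F_g=\oint_{\fB_{i_1}}\!\!\cdots\oint_{\fB_{i_n}}\omega^{(g)}_n,\qquad n\ge1,\quad 2g-2+n>0.
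\end{equation}

This setting includes the usual spectral curves $(\Sigma,x,y)$, where $x$ and $y$ may have poles or logarithms away from the $q_j$. To obtain $S$, glue a neighborhood of each ramification point in the $(x,y)$-plane to a neighborhood of the zero section in $T^*(\Sigma\setminus\{q_j\})$ by $x=x(z)$, $(y-y(z))\,dx=p\,dz$.

\subsubsection{The question}
Eynard and Orantin called the $F_g$ symplectic invariants, expecting them to depend on $\Omega$ rather than on the choice of $x$. Their behavior under the swap of $x$ and $y$ was studied in~\cite{EO08,EO13,Hock}. For the differentials $\omega^{(g)}_n$, the effect of the swap is known~\cite{ABDKS22}, and so is the effect of the more general symplectic duality $XY\phi(\Theta)=1$ of Bychkov, Dunin-Barkowski, Kazarian, and Shadrin~\cite{BDKS,ABDKS24a}. These results compare particular pairs of foliations. To find the origin and the precise form of symplectic invariance is described as a fundamental open problem in~\cite[Section~5.1]{BCG}.

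The strongest solution would be a definition of $F_g$ that uses no foliation. Kontsevich and Soibelman discuss this possibility in~\cite[Section~8]{KS}. They leave the existence of the corresponding wave function as a question (Question~8.2.4 there), and they propose to study it near the discriminant. The same possibility is raised in~\cite{CNST}. The basic test case is a K3 surface, which has no nonsingular foliation, since Bott's vanishing theorem would then give $c_2=0$.

\subsection{Results of the paper}

\subsubsection{Free energies of a quantized surface}
A \emph{quantization} $\cA$ of $(S,\Omega)$ is a sheaf of algebras glued from Moyal algebras by transformations that are even in $\hbar$. Every foliation defines a quantization $\cA_\cF$. Put $\Lambda=\hbar^2\C[[\hbar^2]]$. A curve in a quantized surface has a \emph{charge} in $H^2(\Sigma,\Lambda)$, and we call it \emph{neutral} if the charge vanishes. A neutral curve has a set of \emph{origins}, which is a torsor over $H^1(\Sigma,\Lambda)$. The choice of an origin is the quantum part of the choice of additive constants in the periods of $y\,dx$. Neutrality and origins are carried along when the curve moves. All of this is defined in Section~\ref{sec:quant}, where we also show that \emph{every curve is neutral for some quantization of its neighborhood}.

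Given $F=\sum_{g\ge0}\hbar^{2g}F_g$, we record its Taylor coefficients at a point $a\in\cM$ in a formal function $Z$ of $\theta=\sum t_i\theta_i\in H^0(\Sigma,K)$:
\begin{equation}\label{eq:FZ}
F(a+t)-F(a)=\sum_it_i\,\partial_iF_0(a)+\pi\ii\sum_{i,j}\tau_{ij}t_it_j+\hbar^2\log\frac{Z(\theta)}{Z(0)}.
\end{equation}

\begin{theorem}\label{th:main}
Let $\Sigma$ be a neutral curve in a quantized surface $(S,\Omega,\cA)$, with a marking and an origin. There are holomorphic functions $F_g$, $g\ge1$, on a common neighborhood of $\Sigma$ in $\cM$, canonically defined up to additive constants, with the following properties.
\begin{enumerate}[\upshape(1)]
\item \emph{Symplectic invariance.} At each curve of this neighborhood, $Z$ is given by the explicit formula~\eqref{eq:Z}. It depends only on the completion of $\cA$ along that curve, the marking, and the origin.
\item \emph{Topological recursion.} If $\cA=\cA_\cF$ and $\Sigma$ has only simple tangencies with $\cF$, then $\Sigma$ is automatically neutral and has a canonical origin, for which~\eqref{eq:periods} holds.
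\item \emph{Change of origin.} A change of origin replaces $F(a)$ by $F(a+c)-\sum c_i'a_i$, where $c,c'\in\Lambda^\gamma$ are the coordinates of this change in $H^1(\Sigma,\Lambda)$.
\item \emph{Holomorphic anomaly.} If a change of marking replaces $B$ by $B+\sum\kappa_{ij}\theta_i\otimes\theta_j$, then, up to a constant factor, it replaces $Z$ by
\[
\exp\Bigl(\frac{\hbar^2}{2}\sum_{i,j}\kappa_{ij}\,\partial_{t_i}\partial_{t_j}\Bigr)Z.
\]
\end{enumerate}
\end{theorem}

Property (4) is the holomorphic anomaly equation of~\cite{BCOV} in its wave function form~\cite{Wit}. For topological recursion it is due to~\cite{EMO}.

\subsubsection{The converse of symplectic invariance}
Call \emph{reversal} the operation that replaces $\Omega$ by $-\Omega$, $\cA$ by its opposite algebra, and every cycle of the marking by its negative. We shall see that it does not change $F$.

\begin{theorem}\label{th:converse}
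Let $\Sigma$ and $\Sigma'$ be neutral marked curves with origins in two quantized surfaces. Assume that $\Sigma$ has genus one, or is non-hyperelliptic of genus at least three. The following are equivalent.
\begin{enumerate}[\upshape(i)]
\item The Taylor series of $F$ at $\Sigma$ and of $F'$ at $\Sigma'$ agree, up to constants and the linear terms of $F_0$.
\item Possibly after a reversal, the completions of $\cA$ along $\Sigma$ and of $\cA'$ along $\Sigma'$ are isomorphic, together with their markings and origins.
\end{enumerate}
\end{theorem}

In particular, two such spectral curves in the usual sense have the same free energies, as functions of the filling fractions, only if a formal quantized symplectomorphism relates them, up to reversal.

\subsubsection{The gap condition and K3 surfaces}

\begin{theorem}\label{th:gap}
Let $\Sigma_0$ be an irreducible compact curve in a quantized surface whose only singularity is a node, and suppose that its smoothings are neutral. Mark them so that $\fA_1$ is the vanishing cycle, and let $a_1$ vanish on the nodal curves. For every origin adapted to the node (this fixes one of its $2\gamma$ coordinates),
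\begin{equation}\label{eq:gap}
F=\frac{a_1^2}{2}\log a_1-\frac{\hbar^2}{12}\log a_1+\sum_{g\ge2}\frac{B_{2g}\,\hbar^{2g}}{2g(2g-2)\,a_1^{2g-2}}+F^{\rm reg},
\end{equation}
where $B_{2g}$ are the Bernoulli numbers and the coefficients of $F^{\rm reg}$ are holomorphic near $\Sigma_0$.
\end{theorem}

The gap was discovered in~\cite{HK}. For topological recursion on toric mirror curves it was proved recently in~\cite{FCCZ}; see also~\cite{gapxy}, which uses the $x-y$ swap.

\begin{theorem}\label{th:K3}
Let $S$ be a K3 surface with a very ample line bundle $L$. Then $S$ has a quantization for which all smooth curves of $|L|$ are neutral, so the free energies of all genera are defined on the whole complement of the discriminant in $|L|$. For any such quantization they are, up to additive constants, the only system of functions with the given $F_0$ that obeys the transformation rules {\upshape(3)} and {\upshape(4)} of Theorem~\ref{th:main} and the gap condition~\eqref{eq:gap}.
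\end{theorem}

We do not fix the additive constants in $F_g$. For a rational curve, therefore, only the correlation differentials of Proposition~\ref{prop:indep} carry information, and our results are complementary to those of~\cite{EO13,Hock} on the values of $F_g$.

\subsection{The method}
In~\cite{BDKS} the spectral curve is covered by two discs, with coordinates $X$ and $Y$. An operator $\cD_{\hat\psi}$ on the Fock space passes from one disc to the other, and the $(m,n)$-point functions are found by splitting poles between the discs. We do the same for an arbitrary atlas on an arbitrary curve. We cut $\Sigma$ into regions, identify the surface with a cotangent bundle along each region, and insert the quantized transition maps on the cuts as operators acting on a free field. No ramification points appear.

The picture of a free field glued by $W_{1+\infty}$ transformations was proposed for topological strings in~\cite{ADKMV}, and its relation to noncommutative surfaces in~\cite{DHSV}. Free field descriptions of~\eqref{eq:TR} are given in~\cite{DV,KO}. That the loop equations express regularity in the dual coordinate is a principle of~\cite{ABDKS22,ABDKS24b}. The facts on quantizations that we use are of a standard kind, cf.~\cite{NT,BK}.

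\section{Quantized surfaces and frames along a curve}\label{sec:quant}

\subsection{Quantizations}
In Darboux coordinates, the Moyal product and bracket on $\cO[[\hbar]]$ are
\[
f_1\star f_2=e^{\frac\hbar2(\partial_y\partial_{x'}-\partial_x\partial_{y'})}f_1(x,y)f_2(x',y')\big|_{x'=x,\,y'=y},\qquad
\{f_1,f_2\}=\frac{f_1\star f_2-f_2\star f_1}{\hbar}.
\]
We have $\{y,x\}=1$, and $\cO[[\hbar^2]]$ is a Lie algebra. We write $\ad h=\{h,\cdot\}$.

\begin{definition}
A \emph{quantized canonical transformation} is an isomorphism of Moyal algebras of the form $(1+\hbar^2D_1+\hbar^4D_2+\cdots)\circ\varkappa^*$, where $\varkappa$ is a symplectomorphism and the $D_j$ are holomorphic differential operators. A \emph{quantization} is a sheaf of algebras $\cA$ glued from the Moyal algebras of a Darboux atlas by such lifts of its transition maps. A \emph{chart} of $\cA$ is a local isomorphism with a Moyal algebra that differs from those of the atlas by a quantized canonical transformation.
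\end{definition}

\begin{lemma}\label{lem:darboux}
The following holds locally, also with holomorphic parameters.
\begin{enumerate}[\upshape(a)]
\item The transformations with $\varkappa=\mathrm{id}$ are the $e^{\ad h}$, $h\in\hbar^2\cO[[\hbar^2]]$, with $h$ unique modulo $\Lambda$.
\item If $\tilde x,\tilde y\in\cO[[\hbar^2]]$ and $\{\tilde y,\tilde x\}=1$, then exactly one transformation sends $x,y$ to $\tilde x,\tilde y$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $1+\hbar^{2j}D+\cdots$ is an automorphism, then $D$ is a derivation of the commutative product and of the Poisson bracket. Hence $D$ is a Hamiltonian vector field, and (a) follows by induction on $j$. This also gives uniqueness in (b).

A germ of a symplectomorphism is the composition of an affine map and the flow of a time-dependent Hamiltonian. The affine map preserves $\star$, and the flow is lifted by solving its equation for the Moyal bracket order by order in $\hbar^2$. So we may assume that $(\tilde x,\tilde y)=(x,y)+\hbar^{2j}(u,v)+\cdots$ with $j\ge1$. Then $\partial_xu+\partial_yv=0$, so the correction is Hamiltonian. We remove it and continue by induction.
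\end{proof}

The two functions in~\eqref{eq:adapted} have the same Moyal bracket as $x$ and $y$. Hence~\eqref{eq:adapted} has a canonical lift. This lift acts without quantum corrections on all functions of degree at most one in $y$, so the lifts are compatible with composition. They glue to the quantization $\cA_\cF$. A cotangent bundle is always quantized in this way, using its fibers.

\subsection{Frames, charge, and origins}
Let $\cP$ be the completion of the quantized $T^*\Sigma$ along the zero section. In a local coordinate $z$ it is $\cO_\Sigma[[p,\hbar]]$ with the Moyal product. Changes of $z$ preserve the grading $\deg p=\deg\hbar=1$. The part even in $\hbar$ is a sheaf of Lie algebras
\[
\fg=\prod_{d\ge0}\fg_d,\qquad \fg_d=\Bigl\{\sum_{r+2j=d}f_r(z)\,p^r\hbar^{2j}\Bigr\},\qquad\{\fg_d,\fg_e\}\subset\fg_{d+e-1}.
\]
The degree in $p$ filters $\fg_d$ with quotients $K^{-r}$. Let $\tilde G=\exp\prod_{d\ge2}\fg_d$, with the Campbell--Hausdorff product. It acts on $\cP$ by $e^{\ad h}$. The kernel of the action is the central subgroup $\Lambda$, and we put $G=\tilde G/\Lambda$.

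Let $\hat\cA$ be the completion of $\cA$ with respect to the ideal generated by $\hbar$ and an equation of $\Sigma$. A chart in which $\Sigma$ is a graph $y=\eta(x)$ gives a local isomorphism
\begin{equation}\label{eq:frame}
\varphi\colon\hat\cA\to\cP,\qquad x\mapsto z=x|_\Sigma,\quad y\mapsto\eta(z)+p.
\end{equation}
Two such isomorphisms differ by an automorphism that changes $z$ by terms of degree at least $1$ and $p$ by terms of degree at least $2$. It lies in $G$, by the last step of the proof of Lemma~\ref{lem:darboux} with induction on the degree. Thus the maps~\eqref{eq:frame} generate a $G$-torsor on $\Sigma$, whose sections we call \emph{frames}. An \emph{isomorphism of completions} is an isomorphism of sheaves of algebras, over an isomorphism of curves, that takes frames to frames.

\begin{definition}
The \emph{charge} of $\Sigma$ is the obstruction in $H^2(\Sigma,\Lambda)$ to lifting the torsor of frames to a $\tilde G$-torsor. An \emph{origin} is an isomorphism class of such lifts.
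\end{definition}

On an open Riemann surface the groups $H^2(\Lambda)$ and $H^1(K^{-r})$ vanish. So frames, and sections of the lifted torsor, exist on every proper open subset $U\subset\Sigma$. The \emph{flux} of a section of $G$ over $U$ is the monodromy of its local lifts to $\tilde G$, a class in $H^1(U,\Lambda)$. Once an origin is chosen, a frame has a flux in the same sense, and fluxes are additive. For instance, let $\eta$ be a series in $\hbar^2$ without constant term whose coefficients are holomorphic $1$-forms. Then the shift
\[
T_\eta=e^{-\ad\int\eta}\colon\quad z\mapsto z,\quad p\,dz\mapsto p\,dz+\eta
\]
has flux $-[\eta]$, and every class in $H^1(U,\Lambda)$ is obtained in this way.

Concretely, choose frames near a closed disc and near the closure of its complement. The curve is neutral if and only if the transition between them has zero flux along the boundary circle. In that case there is exactly one origin for which the second frame has zero flux.

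\begin{proposition}\label{prop:exist}
Let $S$ be a tubular neighborhood of $\Sigma$, or a K3 surface. Then $S$ has a quantization for which $\Sigma$ is neutral.
\end{proposition}

\begin{proof}
Consider the exact sequence
\[
H^1(S,\cO/\C)\xrightarrow{\ \delta\ }H^2(S,\C)\to H^2(S,\cO)\to H^2(S,\cO/\C)\to H^3(S,\C)=0.
\]
In the first case $H^2(S,\cO)=0$, because $S$ is connected and not compact~\cite{Siu}. In the second case $H^2(S,\C)\to H^2(S,\cO)$ is onto and kills a K\"ahler class. So in both cases $H^2(S,\cO/\C)=0$, and the image of $\delta$ contains a class that is nonzero on $\Sigma$.

Take a Darboux atlas with Stein contractible intersections, and lift its transition maps by Lemma~\ref{lem:darboux}. If the cocycle condition holds modulo $\hbar^{2j}$, its failure at order $\hbar^{2j}$ is a \v Cech $2$-cocycle with values in $\cO/\C$, and so it can be removed. We may still compose the transitions with $\exp(\hbar^{2j}\ad f_{\alpha\beta})$ for a $1$-cocycle $f$ with values in $\cO/\C$. This changes the charge by $\pm\hbar^{2j}\delta[f]|_\Sigma$ modulo $\hbar^{2j+2}$, so we can cancel the coefficient of $\hbar^{2j}$ in the charge. We conclude by induction on $j$.
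\end{proof}

\subsection{Moving the curve}\label{sec:moving}

\begin{lemma}\label{lem:cotangent}
Let $U$ be a relatively compact open part of a smooth connected noncompact curve embedded in $S$. Near $U$, the quantized surface is isomorphic to a neighborhood of the zero section in $T^*U$.
\end{lemma}

\begin{proof}
The curve is Stein, so it has a holomorphic tubular neighborhood~\cite[Theorem~3.3.3]{For}. Its fibers form a transverse foliation $\cF$. The adapted coordinates with $y=0$ on the curve identify a neighborhood of $U$ with an open subset $U\times\text{disc}$ of $T^*U$. This set is Stein and has $H^2(\C)=0$, hence $H^1(\cO/\C)=0$. By Lemma~\ref{lem:darboux}, the local isomorphisms between $\cA$ and $\cA_\cF$ can therefore be glued, order by order in $\hbar^2$.
\end{proof}

We call such an isomorphism a \emph{cotangent chart}. Take two of them, ``in'' and ``out'', with base variables $z$ and $w$, that overlap near a loop in $\Sigma$. A nearby curve $\Sigma_b$, $b\in\cM$, is a graph in both. So~\eqref{eq:frame} gives frames $\varphi_b^{\ins}$, $\varphi_b^{\out}$, and the base variables are related on $\Sigma_b$ by a map $w=w_b(z)$. We write $\Phi_b=\varphi_b^{\out}(\varphi_b^{\ins})^{-1}$ in the coordinate $z$.

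Let $\partial$ be a vector field on $\cM$, let $ds$ be the corresponding holomorphic form on $\Sigma_b$, and put $v=\partial w_b/\partial_zw_b$. In each chart, $ds$ is the derivative of the $1$-form whose graph is $\Sigma_b$. Differentiating~\eqref{eq:frame} gives $\partial\varphi^{\ins}_b=-\ad s\circ\varphi_b^{\ins}$ and $\partial\varphi_b^{\out}=\ad(vp-s)\circ\varphi_b^{\out}$. Hence
\begin{equation}\label{eq:dPhi}
\partial\Phi_b\circ\Phi_b^{-1}=\ad\bigl(vp-s+\Phi_b(s)\bigr).
\end{equation}
The Hamiltonian on the right is single-valued along the loop even if $s$ is not, because $\Phi_b$ fixes constants. Therefore \emph{the flux of $\Phi_b$ does not depend on $b$}. This remains true if one of the charts is defined on a ball in $S$ and depends on $b$, since the derivative of such a chart has a single-valued Hamiltonian.

Apply this to charts near a small disc and near its complement. It follows that neutrality is preserved under deformations. We transport an origin to $\Sigma_b$ by keeping the flux of $\varphi_b^{\out}$ constant. By the same statement, applied to loops that generate $H_1(\Sigma)$, the transport does not depend on the charts.

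\section{Operator formalism and the partition function}

\subsection{The free field}
Fix a marking and a formal parameter $\theta\in H^0(\Sigma,K)$. An \emph{observable} is a value at a point, or an integral along a circle, of a differential polynomial in an indeterminate $1$-form $P=P(z)\,dz$, written in a chosen local coordinate $z$. For observables with disjoint supports, $\langle O_1\cdots O_n\rangle$ is defined by Wick's rule. We sum over all ways to pair some of the factors $P$, replace each unpaired factor by $\theta$, and replace each pair by $\hbar^2B$. For a pair inside one observable we use $\hbar^2\bigl(B-\frac{dz_1dz_2}{(z_1-z_2)^2}\bigr)$ instead; this is normal ordering in $z$.

The right side of an oriented circle is called its outside. In a product $O_1O_2$ of integrals along the same circle, the contour of $O_1$ is moved slightly outside. An identity between such products means an identity in every correlator whose other observables stay away from these contours. A \emph{scalar} is a series in $\hbar$ that depends neither on $\theta$ nor on the other observables. We write $\equiv$ for equality up to adding a scalar, and $\doteq$ for equality up to a scalar factor.

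Let $\cS(u)=(e^{u/2}-e^{-u/2})/u$. For a section $h$ of $\fg$ near an oriented circle $C$ we define the observable $\hat h=\hat h_C$ by linearity in $h$ and the generating series
\begin{equation}\label{eq:hat}
\widehat{f(z)e^{up}}=-\frac1{\hbar^2}\Res_Cf(z)\,\frac{e^{u\,\cS(u\hbar\partial_z)P(z)}-1}{u}\,dz.
\end{equation}
For example, $\hat f=-\hbar^{-2}\Res_CfP$ and $\widehat{fp}=-\frac12\hbar^{-2}\Res_Cf(z)P(z)^2dz$. We give $P$, $\theta$, and $\hbar$ degree one. If $h\in\fg_d$, then $\hat h$ has degree $d-1$. All series below converge with respect to this degree.

\begin{lemma}\label{lem:W}
The observables $\hat h$ have the following properties.
\begin{enumerate}[\upshape(a)]
\item Up to adding a scalar, $\hat h$ does not depend on the coordinate $z$.
\item If $h$ is defined near the closure of a region $R$ that contains no other observables, then $\sum_{C\subset\partial R}\hat h_C\equiv0$.
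\item $[\hat h_1,\hat h_2]\equiv\widehat{\{h_1,h_2\}}$. The scalar is the integral along $C$ of a bilinear differential expression, with constant coefficients, in the coefficients of $h_1$ and $h_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the normally ordered expression
\[
V(z,w)=\frac{\sqrt{dz\,dw}}{z-w}\exp\Bigl(\frac1\hbar\int_w^zP\Bigr),
\]
expanded near the diagonal. Its correlators do not depend on the coordinate. Indeed, under a change $z\to\tilde z$ the change of the prefactor cancels that of the normal ordering, because
\[
\int_w^z\!\!\int_w^z\Bigl(\frac{d\tilde z_1d\tilde z_2}{(\tilde z_1-\tilde z_2)^2}-\frac{dz_1dz_2}{(z_1-z_2)^2}\Bigr)=\log\frac{\tilde z'(z)\,\tilde z'(w)\,(z-w)^2}{(\tilde z(z)-\tilde z(w))^2}.
\]
Weyl ordering, $f e^{up}\mapsto e^{u\hbar\partial_z/2}fe^{u\hbar\partial_z/2}$, assigns to $h$ a differential operator $D_h$ on half-differentials. This map is multiplicative, and it is independent of the coordinate on the generators $f$ and $fp$, hence on all of $\fg$. Let $V_0$ be $\langle V\rangle$ at $\theta=0$, so that $V-V_0$ is regular on the diagonal. Integration by parts in~\eqref{eq:hat} gives
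\[
\hat h\equiv-\hbar^{-1}\Res_C\bigl(D_h(V-V_0)\bigr)\big|_{w=z},
\]
where $D_h$ acts on $z$. In any correlator the integrand is a well-defined holomorphic $1$-form away from the other observables. This proves (a), and (b) follows from Cauchy's theorem.

Statement (c) is the free field realization of $W_{1+\infty}$, cf.~\cite{KR}. By Wick's rule, $V(z_1,w_1)V(z_2,w_2)$ is its normally ordered product times $\frac{(z_1-z_2)(w_1-w_2)}{(z_1-w_2)(w_1-z_2)}$. Omitting the differentials, its singular terms are $V(z_1,w_2)/(w_1-z_2)$ and $-V(z_2,w_1)/(z_1-w_2)$. Now
\[
\widehat{fe^{up}}\equiv-\hbar^{-1}\Res_Cf(z)\,V\bigl(z+\tfrac{u\hbar}2,z-\tfrac{u\hbar}2\bigr),
\]
and exchanging two contours picks up the residues at these two poles. They give the two terms of the Moyal bracket, since
\[
f_1e^{u_1p}\star f_2e^{u_2p}=f_1\bigl(z-\tfrac{u_2\hbar}2\bigr)f_2\bigl(z+\tfrac{u_1\hbar}2\bigr)e^{(u_1+u_2)p}.
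\]
The scalar comes from the leading term $1/(z-w)$ of $V$ and has the stated form.
\end{proof}

For a section $\Phi=\exp h$ of $\tilde G$ near $C$, put $\hat\Phi=e^{\hat h}$. This converges because $\hat h$ has positive degree. By (c),
\begin{equation}\label{eq:group}
\widehat{\Phi_1\Phi_2}\doteq\hat\Phi_1\hat\Phi_2,\qquad\hat\Phi\,\hat k\,\hat\Phi^{-1}\equiv\widehat{\Phi(k)}\quad(k\in\fg).
\end{equation}

\subsection{Definition of the partition function}
Let $\Sigma$ be neutral, with an origin.

\begin{definition}
A \emph{patchwork} consists of finitely many disjoint oriented circles that cut $\Sigma$ into regions, each circle separating two different regions, and of a section of the lifted torsor near the closure of each region. Near a circle $C$ the two sections are related by $\varphi^{\out}=\Phi_C\varphi^{\ins}$, with $\Phi_C$ in $\tilde G$. The \emph{partition function} is
\begin{equation}\label{eq:Z}
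Z(\theta)=\Bigl\langle\prod_C\hat\Phi_C\Bigr\rangle.
\end{equation}
\end{definition}

In each degree, \eqref{eq:Z} is a finite sum of contour integrals. Reversing a circle changes the signs of both $\log\Phi_C$ and $\Res_C$, so the orientations do not matter.

If we average over the order of the parallel contours in each power $\hat h^n$, the usual argument shows that $\log Z$ is the sum over connected Wick diagrams. Each vertex carries $\hbar^{-2}$ times a series in $\hbar^2$, and each edge carries $\hbar^2$. So $\log Z$ is a sum of terms $\hbar^{2g-2}\times(\text{a form of degree $n$ in $\theta$})$, where $g\ge0$ and $2g-2+n>0$.

\begin{proposition}\label{prop:indep}
Up to a scalar factor, $Z$ does not depend on the patchwork. The correlators $Z^{-1}\langle P(z_1)\cdots P(z_n)\prod_C\hat\Phi_C\rangle$ depend on the patchwork only through the frames near $z_1,\dots,z_n$.
\end{proposition}

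\begin{proof}
Multiply the section on a region $R$ that contains no $z_i$ by $\exp k$, and orient $\partial R$ so that $R$ is inside. By~\eqref{eq:group}, each $\hat\Phi_C$ with $C\subset\partial R$ is replaced by $\hat\Phi_Ce^{-\hat k_C}$, up to a scalar factor. Lemma~\ref{lem:W}(b), applied repeatedly to the innermost contours, replaces $\exp(-\sum_C\hat k_C)$ by a scalar. So this move is harmless, and so is adding or erasing a circle with $\Phi_C=1$.

Given two patchworks, add to both the same small circles around the points $z_i$ and around one auxiliary point. Choose one section on the complement of these points and one on the auxiliary disc. By the first move we can make both patchworks use these sections, and then we erase all the old circles. The sections on the discs around the $z_i$ may still differ by constants in $\Lambda$. This has no effect, since $\hat1_C=-\hbar^{-2}\Res_CP$ vanishes in all correlators when $C$ bounds a disc.
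\end{proof}

\begin{remark}
The connected parts of these correlators are mixed correlation differentials, with a separate frame for each argument. They play the role of the $(m,n)$-differentials of~\cite{BDKS}. The second identity in~\eqref{eq:group}, with $k=f(z)$, expresses the field in one frame as a differential polynomial in the field in another.
\end{remark}

\subsection{Change of marking and of origin}
The operators $\hat\Phi_C$ do not depend on the marking. Adding $\sum\kappa_{ij}\theta_i\otimes\theta_j$ to $B$ adds to Wick's rule the pairings generated by $\frac{\hbar^2}2\sum\kappa_{ij}\partial_{t_i}\partial_{t_j}$. This proves part (4) of Theorem~\ref{th:main}.

Now use a patchwork with one circle $C$, which bounds a small disc away from the cycles of the marking. For $f$ holomorphic near $C$, put
\begin{equation}\label{eq:cauchy}
\xi_f(z)=\Res_{w\in C}f(w)B(w,z).
\end{equation}
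This form is holomorphic on each side of $C$, has vanishing $\fA$-periods, and satisfies $\xi_f^{\ins}-\xi_f^{\out}=df$. These properties characterize it. Also $\oint_{\fB_i}\xi_f=\Res_Cf\theta_i$.

Any other origin is obtained by applying a shift $T_\eta$ to the outer frame. Put $c_i=\Res_{\fA_i}\eta$ and $c_i'=\oint_{\fB_i}\eta$, and write $\eta=df$ near $C$. Then $\hat\Phi$ is replaced by $e^{-\hat f}\hat\Phi$, up to a scalar factor. The pairings with $e^{-\hat f}$ shift $P$ inside $\hat\Phi$ by $\xi_f^{\ins}$. This form and $\xi_f^{\out}+\eta$ glue to the holomorphic form $\sum c_i\theta_i$. Hence the new partition function is
\[
Z'(\theta)\doteq e^{\hbar^{-2}\Res_Cf\theta}\,Z\Bigl(\theta+\sum c_i\theta_i\Bigr),\qquad \Res_Cf\theta_i=2\pi\ii\sum_j\tau_{ij}c_j-c_i'.
\]
Substituting this in~\eqref{eq:FZ} gives part (3), once we know that $F$ exists.

\subsection{Variation of the curve}
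We now prove that the series~\eqref{eq:Z} for nearby curves come from one function $F$. Use two fixed cotangent charts, near the disc and near its complement, as in Section~\ref{sec:moving}. Compose the outer one with a shift so that its frame has zero flux. Then $Z_b=\langle\hat\Phi_b\rangle$ is the partition function of $\Sigma_b$ with the transported origin, and its coefficients are holomorphic in $b$.

Let $\partial=\partial_i$, taken at fixed $t$ and $z$, and let $s$ be a primitive of $\theta_i$ on the disc. By~\eqref{eq:dPhi}, Lemma~\ref{lem:W}(c), and~\eqref{eq:group},
\begin{equation}\label{eq:dhat}
\partial\hat\Phi=\widehat{vp}\,\hat\Phi-\hat s\,\hat\Phi+\hat\Phi\,\hat s+\text{scalar}\cdot\hat\Phi.
\end{equation}
Since $s$ is holomorphic on the disc, $\langle\hat\Phi\hat s\rangle=0$. For the same reason $\Res_Cs\theta=0$ and $\xi_s^{\ins}=\theta_i$, so $-\langle\hat s\hat\Phi\rangle=\partial_{t_i}Z$.

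We must also differentiate $\theta$ and $B$ in Wick's rule. The derivative of $\theta$ at fixed $z$ exceeds its derivative at fixed $w$ by $d(v\theta)$, where $v$ is regarded as a vector field, and the latter derivative has zero $\fA$-periods. The same holds for $B(\cdot,z_2)$ with $z_2$ in the disc, whose polar part does not depend on $b$. By the characterization of~\eqref{eq:cauchy}, inside the disc we have
\[
\partial\theta(z_1)=\Res_Cv\,\theta\,B(\cdot,z_1),\qquad\partial B(z_1,z_2)=\Res_Cv\,B(\cdot,z_1)B(\cdot,z_2).
\]
These variations cancel the terms of $\langle\widehat{vp}\,\hat\Phi\rangle$ in which $\widehat{vp}$ is paired with $\hat\Phi$ once and twice, respectively. What remains is $\langle\widehat{vp}\rangle Z$. The $\fB$-periods of $\partial\theta_j=\xi_{v\theta_j}$ give $\Res_Cv\theta_j\theta_k=2\pi\ii\,\partial_i\tau_{jk}$. Altogether,
\[
(\partial_i-\partial_{t_i})\,\hbar^2\log Z=-\pi\ii\sum_{j,k}\partial_i\tau_{jk}\,t_jt_k+(\text{terms independent of }t).
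\]

Let $H(a,t)$ be the right hand side of~\eqref{eq:FZ}. The last equation says that $(\partial_i-\partial_{t_i})H$ is independent of $t$. So $\partial_{t_j}H(a,t)$ is the Taylor expansion of $H_j(a+t)$, where $H_j(a)=\partial_{t_j}H(a,0)$. In particular, the form $\sum H_j\,da_j$ is closed. Its primitive $F$ satisfies~\eqref{eq:FZ} and equals $F_0$ modulo $\hbar^2$ and constants. Together with Proposition~\ref{prop:indep}, this proves the existence statement and part (1) of Theorem~\ref{th:main}.

\section{Loop equations and topological recursion}

Here we prove part (2) of Theorem~\ref{th:main}. Let $\cA=\cA_\cF$.

\subsection{The patchwork of a foliation}
Away from the points $q_j$, all adapted charts give the same frame $\varphi^{\out}$. Near $q_j$ we can choose adapted coordinates in which $\Sigma$ is the Airy curve $x=z^2/2$, $y=z$. To do so, subtract from $y$ its $\sigma_j$-even part, define $z$ by $\int_{q_j}y\,dx=z^3/3$, and take $z^2/2$ as the new $x$.

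The linear map $(x,y)\mapsto(y,-x)$ preserves the Moyal product. It gives a chart in which $\Sigma$ is a graph near $q_j$, and hence a frame $\varphi^{\ins}$. Explicitly,
\[
\varphi^{\out}\colon(x,y)\mapsto(z^2/2,\ z+p/z),\qquad\varphi^{\ins}\colon(x,y)\mapsto(z^2/2-p,\ z).
\]
The transition $\Phi=\varphi^{\out}(\varphi^{\ins})^{-1}$ is therefore
\begin{equation}\label{eq:airy}
\Phi(z)=z+\frac pz,\qquad\Phi(p)=p+\frac{p^2}{2z^2}-\frac{\hbar^2}{8z^4}.
\end{equation}
It is homogeneous for the weights $1,2,3$ of $z,p,\hbar$. So, up to a constant, its Hamiltonian is a series in the monomials $p^r\hbar^{2l}z^{3-2r-6l}$. No term $\hbar^{2l}\log z$ occurs, as $6l\ne3$. Thus $\Phi$ has zero flux. It follows that $\Sigma$ is neutral, and these frames define an origin and a patchwork with one small circle around each $q_j$.

Set $\theta=0$, and write $\langle\!\langle X\rangle\!\rangle=Z^{-1}\langle X\prod\hat\Phi_C\rangle$ for observables $X$ outside the circles. Put $Y=y\,dx+P$, and define $\omega^{(g)}_n$ by the connected correlators
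\[
\langle\!\langle Y(z_1)\cdots Y(z_n)\rangle\!\rangle^\circ=\sum_{g\ge0}\hbar^{2g-2+2n}\omega^{(g)}_n.
\]
The diagrams without vertices give $\omega^{(0)}_1=y\,dx$ and $\omega^{(0)}_2=B$. Those with vertices contribute only for $2g-2+n>0$. They are iterated residues at the $q_j$, in which $z_i$ enters through $B(z_i,\cdot)$. So these $\omega_n^{(g)}$ have poles only at the $q_j$, no residues, and vanishing $\fA$-periods. This is the projection property. Since $\partial_{t_i}$ replaces one factor $P$ by $\theta_i=\oint_{\fB_i}B$, they also satisfy~\eqref{eq:periods}. It remains to prove~\eqref{eq:TR}.

\subsection{Loop equations}
Fix $q=q_j$, with its circle $C$ and involution $\sigma$. Let $\mathfrak l$ be the Lie algebra of functions $\ell=f(x)+e(x)y$ with $f$ and $e$ holomorphic at $x=0$. We have $\{y,\mathfrak l\}=\mathfrak l$, so $\mathfrak l$ is spanned by brackets. Put $\mathsf Y=Y/dx$ and
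\[
L_\ell=-\hbar^{-2}\Res_C\bigl(f(x)\,\mathsf Y+\tfrac12e(x)\,\mathsf Y^2\bigr)dx,
\]
with normal ordering in $x$, which is a local coordinate along $C$. The field $Y$ has the same pairings as $P$, so Lemma~\ref{lem:W}(c) applies to these operators. The scalar there is the integral of a holomorphic form in $x$, so it vanishes, and $[L_{\ell_1},L_{\ell_2}]=L_{\{\ell_1,\ell_2\}}$ holds exactly.

On the other hand, by Lemma~\ref{lem:W}(a) and~\eqref{eq:group},
\[
L_\ell\equiv\widehat{\varphi^{\out}(\ell)}\equiv\hat\Phi\,\widehat{\varphi^{\ins}(\ell)}\,\hat\Phi^{-1},
\]
and $\varphi^{\ins}(\ell)$ is holomorphic on the disc. By Lemma~\ref{lem:W}(b), $\langle\!\langle XL_\ell\rangle\!\rangle=c(\ell)\langle\!\langle X\rangle\!\rangle$ for all $X$ outside $C$, with a scalar $c(\ell)$. Applying this twice shows that $c$ vanishes on brackets. Hence $c=0$.

As $f$ and $e$ are arbitrary, the correlators of
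\[
Q(x)=\mathsf Y(z)+\mathsf Y(\sigma z)\qquad\text{and}\qquad\mathsf Y^2(z)+\mathsf Y^2(\sigma z)
\]
are holomorphic at $x=0$. Consider the correlators of $Q(x_1)Q(x_2)-2\hbar^2/(x_1-x_2)^2$. They have no pole on the diagonal, and by what we just proved they have none along $x_1=0$ or $x_2=0$. On the diagonal this observable equals $\mathsf Y^2(z)+\mathsf Y^2(\sigma z)+2\,\mathsf Y(z)\mathsf Y(\sigma z)$. So the correlators of $\mathsf Y(z)\mathsf Y(\sigma z)$ are holomorphic at $x=0$ as well.

In terms of connected correlators, the statements on $Q$ and on $\mathsf Y(z)\mathsf Y(\sigma z)$ are the linear and quadratic loop equations. These equations and the projection property imply~\eqref{eq:TR}, by~\cite[Section~2]{BS} or~\cite{BEO}. This completes the proof of Theorem~\ref{th:main}.\qed

\section{The converse of symplectic invariance}

\begin{proof}[Proof of Theorem~\ref{th:converse}]
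A reversal composes all frames with the anti-automorphism $p\mapsto-p$. It replaces each Hamiltonian $h(z,p)$ by $-h(z,-p)$, which by~\eqref{eq:hat} amounts to $P\mapsto-P$. It also replaces $\theta_i$ by $-\theta_i$ and preserves $B$ and $\tau$. So $F$ is unchanged, and (ii) implies (i) by Theorem~\ref{th:main}.

Assume (i). The period matrices agree. By the Torelli theorem there is an isomorphism $\Sigma\cong\Sigma'$ that matches the markings up to a common sign, and after a reversal we may identify the two marked curves. Then $Z'\doteq Z$.

Fix a point $q$ and a disc $D$ around it. Choose sections of both lifted torsors over $D$ and over $\Sigma\setminus q$, with transitions $\Phi,\Phi'\in\tilde G(D\setminus q)$. We shall modify the primed sections until $\Phi'=\Phi$. By Proposition~\ref{prop:indep}, the relation $Z'\doteq Z$ persists under these modifications.

Suppose that $\Phi'=\exp(h_d+h_{d+1}+\cdots)\Phi$, with $h_e\in\fg_e(D\setminus q)$ and $h_d\ne0$. By~\eqref{eq:group},
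\[
Z'/Z\doteq1+\langle\hat h_d\rangle+(\text{terms of degree}\ge d).
\]
Hence $\langle\hat h_d\rangle$ is independent of $\theta$. Let $\hbar^{d-r}fp^r$ be the term of $h_d$ of highest degree in $p$, so that $f$ is a section of $K^{-r}$ on $D\setminus q$. The part of $\langle\hat h_d\rangle$ of degree $r+1$ in $\theta$ is
\[
-\frac{\hbar^{d-r-2}}{r+1}\,\res_{q}f\,\theta^{r+1}.
\]
It vanishes for all $\theta$, so $f$ is orthogonal to every product of $r+1$ holomorphic forms. These products span $H^0(\Sigma,K^{r+1})$. In genus one this is obvious, and for non-hyperelliptic curves it is Max Noether's theorem~\cite[Chapter~III]{ACGH}. By Serre duality the class of $f$ in $H^1(\Sigma,K^{-r})$ is zero. Thus $f=f^{\ins}-f^{\out}$, with the two terms holomorphic on $D$ and on $\Sigma\setminus q$, respectively.

Both open sets are Stein, so $f^{\ins}$ and $f^{\out}$ are the leading coefficients of sections $k^{\ins}$ and $k^{\out}$ of $\fg_d$ of degree $r$ in $p$. Multiplying the primed sections by $\exp k^{\ins}$ and $\exp k^{\out}$ replaces $h_d$ by $h_d+k^{\out}-k^{\ins}$, which has lower degree in $p$. After finitely many steps $h_d=0$, and we pass to $d+1$.

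The modifications converge in the degree, and in the limit $\Phi'=\Phi$. Matching the sections over $D$ and over $\Sigma\setminus q$ now gives an isomorphism of the completions and of the lifted torsors. This is (ii).
\end{proof}

\section{Nodal curves and K3 surfaces}

\subsection{The patchwork near a node}
We turn to Theorem~\ref{th:gap}. The normal bundle of $\Sigma_0$ is its dualizing sheaf, so its deformations $\Sigma_b$ are again unobstructed, with coordinates $a_1,\dots,a_\gamma$. By Vey's volume-preserving Morse lemma~\cite{Vey}, applied with parameters, an equation of $\Sigma_b$ near the node is a function of $xy$ in suitable Darboux coordinates, holomorphic in $b$. Thus
\[
\Sigma_b=\{xy=a\},\qquad a=\Res_{\fA_1}y\,dx=a_1.
\]
We lift these coordinates to a chart by Lemma~\ref{lem:darboux}. For $a\ne0$, the charts $(x,y)$ and $(y,-x)$ give two frames $\varphi_x$ and $\varphi_y$. An origin is \emph{adapted to the node} if $\varphi_x$ has zero flux along $\fA_1$. By Section~\ref{sec:moving}, transport preserves this condition.

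In the coordinate $z=\log x$, both frames send $xy$ to $a+p$, while $\varphi_x(y)=e^{-z}(a+p)$ and $\varphi_y(y)=ae^{-z}$. So $\Phi=\varphi_x\varphi_y^{-1}$ fixes $p$ and multiplies $e^{-z}$ by $1+p/a$. Since $\{h(p),e^{-z}k(p)\}=-e^{-z}k(p)\,\cS(\hbar\partial_p)h'(p)$, we obtain
\begin{equation}\label{eq:neck}
\Phi=e^{\ad h(p)},\qquad\cS(\hbar\partial_p)\,h'(p)=-\log(1+p/a).
\end{equation}
In particular, $\Phi$ has zero flux.

Fix a small $\rho$ and cut $\Sigma_b$ along the circles $|x|=2\rho$, $|x|=|y|$, and $|y|=2\rho$. Use $\varphi_x$ between the first two circles and $\varphi_y$ between the last two. On the remaining region use a fixed cotangent chart along the smooth part of $\Sigma_0$, composed with a fixed shift so that its frame has zero flux. Then
\[
Z_b=\langle\hat\Phi_x\,\hat\Phi\,\hat\Phi_y\rangle,
\]
where $\Phi_x$ and $\Phi_y$ are the transitions on the two outer circles. The constant terms of the three Hamiltonians contribute only a factor $e^{\mathrm{const}\cdot t_1/\hbar^2}$. We shall use only second derivatives of $\log Z$, so we may choose these constants freely. In particular, we may assume that the Hamiltonians of $\Phi_x$ and $\Phi_y$ are holomorphic in $b$, also at $a=0$.

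\subsection{Proof of the gap condition}
Write $P=\bigl(t_1+\hbar\sum_{n\ne0}J_nx^{-n}\bigr)\,dx/x$ near the middle circle. The zero mode equals $t_1$ in all correlators, because $\oint_{\fA_1}B=0$. We have $[J_n,J_m]=n\,\delta_{n+m,0}$, and normal ordering in $x$ puts the $J_n$ with $n>0$ on the right. So products of integrals along this circle can be computed as operators on the bosonic Fock space.

By the boson-fermion correspondence (see the formulas for the operator $\mathcal E(u,z)$ in~\cite[Section~2.4]{BDKS}), $\widehat{e^{up}}$ is diagonal in the basis of Schur functions. Its eigenvalue on $s_\lambda$ is
\[
-\frac1{\hbar^2}\Bigl(\frac{e^{ut_1}}{u\,\cS(u\hbar)}-\frac1u\Bigr)-u\,\cS(u\hbar)\sum_{(i,j)\in\lambda}e^{u(t_1+\hbar(j-i))}.
\]
With~\eqref{eq:neck}, this gives $\hat\Phi=e^{\varepsilon(t_1)}\cD$, where
\begin{equation}\label{eq:content}
\hbar^2\varepsilon''(t_1)=\frac1{\cS(\hbar\partial_{t_1})^2}\log\Bigl(1+\frac{t_1}a\Bigr),\qquad
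\cD s_\lambda=\prod_{(i,j)\in\lambda}\Bigl(1+\frac{t_1+\hbar(j-i)}a\Bigr)s_\lambda.
\end{equation}

\begin{lemma}\label{lem:bounded}
Every coefficient of $\langle\hat\Phi_x\cD\hat\Phi_y\rangle$ is bounded as $a\to0$.
\end{lemma}

\begin{proof}
The part of $\cD$ of degree $m$ is $a^{-m}E_m$, where the eigenvalue of $E_m$ is the $m$th elementary symmetric function of the numbers $t_1+\hbar(j-i)$. It is a polynomial in their power sums, so by~\eqref{eq:hat}
\[
E_m=\sum_{|\mu|=|\nu|}c_{\mu\nu}J_{-\mu}J_\nu.
\]
Here $\mu$ and $\nu$ are partitions of bounded length, $J_\nu=\prod J_{\nu_i}$, and $c_{\mu\nu}$ grows at most polynomially in $|\nu|$. Since $E_ms_\lambda=0$ for $|\lambda|<m$, induction on $|\nu|$ gives $c_{\mu\nu}=0$ for $|\nu|<m$.

The vanishing cycle is an $\fA$-cycle, so the forms $\theta_i$ and $B$ extend holomorphically to $a=0$ away from the node~\cite[Chapter~III]{Fay}, \cite{Yam}. Let $N=\Sigma_b\cap\{|x|,|y|\le\rho\}$. Consider the forms $\theta_i$, the forms $B(\cdot,w)$ with $w$ near the outer circles, and
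\[
B-\frac{dx_1dx_2}{(x_1-x_2)^2}=B-\frac{dy_1dy_2}{(y_1-y_2)^2}.
\]
After division by $dx/x$ in each variable on $N$, they are holomorphic functions on $N$ or on $N\times N$. They are bounded uniformly in $b$ on $\partial N$, respectively on $\partial N\times\partial N$, hence everywhere by the maximum principle.

By Cauchy's estimates on the two boundary circles, in any Wick diagram $J_{-n}$ contributes $O(\rho^{-n})$ and $J_n$ contributes $O(|a|^n\rho^{-n})$, for $n>0$. So $J_{-\mu}J_\nu$ contributes $O\bigl((|a|/\rho^2)^{|\nu|}\bigr)$. Summing over $|\nu|\ge m$, we see that $E_m$ contributes $O(|a|^m)$.
\end{proof}

By~\eqref{eq:FZ} and~\eqref{eq:content},
\begin{multline*}
\partial_i\partial_jF-\delta_{i1}\delta_{j1}\,\cS(\hbar\partial_a)^{-2}\log a\\
=\bigl(2\pi\ii\,\tau_{ij}-\delta_{i1}\delta_{j1}\log a\bigr)+\hbar^2\partial_{t_i}\partial_{t_j}\log\langle\hat\Phi_x\cD\hat\Phi_y\rangle\big|_{t=0}.
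\end{multline*}
The first term on the right is holomorphic at $a=0$ by~\cite{Fay,Yam}. The second is single-valued for $a\ne0$, because the correlator uses only the $\fA$-cycles of the marking. It is bounded by Lemma~\ref{lem:bounded}, so it is holomorphic too. Finally, $\cS(u)^{-2}=\sum_{g\ge0}(1-2g)B_{2g}u^{2g}/(2g)!$, and integrating twice gives~\eqref{eq:gap}. This proves Theorem~\ref{th:gap}.\qed

\subsection{K3 surfaces}

\begin{proof}[Proof of Theorem~\ref{th:K3}]
The smooth curves of $|L|$ form a connected family. So existence follows from Proposition~\ref{prop:exist}, Section~\ref{sec:moving}, and Theorems~\ref{th:main} and~\ref{th:gap}.

Let $F'$ be another system. That is, it assigns germs $F_g'$ to each smooth curve with a marking and an origin, compatibly with transport, it has $F_0'=F_0$, and it satisfies (3), (4), and~\eqref{eq:gap}. Suppose that $dF'_k=dF_k$ for all $k<g$, and put $\alpha=d(F'_g-F_g)$.

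By (3), $\alpha$ does not depend on the origin. Normalize $Z(0)=Z'(0)=1$. Then $Z'-Z$ has no terms of degree below $2g-1$, and its term of degree $2g-1$ is $\hbar^{2g-2}\alpha(\theta)$. The operator in (4) preserves the degree and fixes linear functions of $\theta$. So $\alpha$ does not depend on the marking either. It is thus a holomorphic $1$-form on the complement of the discriminant.

By Lefschetz theory, a general point of the discriminant is a curve with one node. The vanishing cycles are conjugate under monodromy up to sign, and they span $H_1(\Sigma)$ because $H_1(S)=0$. Hence they do not separate $\Sigma$, and this nodal curve is irreducible. By~\eqref{eq:gap}, $\alpha$ extends across such points, and by Hartogs' theorem it extends to the projective space $|L|$. Therefore $\alpha=0$, and we conclude by induction on $g$.
\end{proof}

\section{Specializations and examples}

\subsection{Computations for small \texorpdfstring{$g$}{g} and \texorpdfstring{$n$}{n}}
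Let $\frac12f(z)p^2+\hbar^2e(z)$ be the part of degree two of $\log\Phi_C$. Let $\beta(z)\,dz^2$ be the value of $B-\frac{dz_1dz_2}{(z_1-z_2)^2}$ on the diagonal. The terms of degree one in~\eqref{eq:Z} give, for any quantized surface,
\[
\partial_i\partial_j\partial_kF_0=-\sum_C\Res_Cf\,\frac{\theta_i\theta_j\theta_k}{dz^2},\qquad
\partial_iF_1=-\sum_C\Res_C\Bigl(\frac{f\beta}2+\frac{f''}{24}+e\Bigr)\theta_i.
\]
For the transition~\eqref{eq:airy} we have $f=1/z$ and $e=-1/(24z^3)$. For $B=dz_1dz_2/(z_1-z_2)^2$, the same diagrams give $\omega^{(0)}_3=-\prod_{i=1}^3dz_i/z_i^2$ and $\omega^{(1)}_1=-dz/(8z^4)$. These are the values of~\eqref{eq:TR} on the Airy curve.

\subsection{The free energy depends on the foliation}
Let $E=\C/(\mathbb Z+\tau\mathbb Z)$, with coordinate $w$. Let $S$ be the product of $E$ and a small disc with coordinate $\upsilon$, and let $\Omega=d\upsilon\wedge dw$. The curves are $E\times\{\upsilon\}$, and $a=\upsilon/(2\pi\ii)$. The foliation $w=\mathrm{const}$ is transverse to them, so it gives $dF_1=0$.

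Now let $R=1/(\wp-c_0)$, where $c_0$ is not a critical value of $\wp$. Let $\chi(\upsilon)$ be any holomorphic function with an inverse $\psi$, and consider the foliation by the level sets of
\[
x=R(w)+\chi(\upsilon).
\]
It is nonsingular, and it is simply tangent to each curve at the four points $w_j$ with $2w_j=0$. Near $w_j$ put $\zeta=w-w_j$, so that $\sigma_j\zeta=-\zeta$ and $R=R(w_j)+r_j\zeta^2+\cdots$. The adapted coordinate is $y=-\int_{w_j}^w\psi'(x-R(w'))\,dw'$. On the curve it equals
\[
y=-\psi'\zeta-\tfrac23r_j\psi''\zeta^3+O(\zeta^5),
\]
where the derivatives of $\psi$ are taken at $\chi(\upsilon)$. We have $B(w,\sigma_jw)=-(\wp(2w)+c)\,dw^2$ for a constant $c$. So~\eqref{eq:TR} and~\eqref{eq:periods} give
\[
\frac{dF_1}{d\upsilon}=\frac1{\psi'}\sum_j\res_{w=w_j}\frac{(\wp(2w)+c)\,dw}{2R'(w)}\Bigl(1-\frac{2r_j\psi''}{3\psi'}\zeta^2\Bigr).
\]
The term $1$ in the bracket contributes the sum of all residues of a meromorphic form on $E$, which is zero. The other term contributes $-\psi''/(24\psi'^2)$ at each of the four points. Since $-\psi''/\psi'^2=\chi''/\chi'$, we obtain
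\[
F_1=\tfrac16\log\chi'(\upsilon)+\mathrm{const}.
\]

Thus, for one and the same family of curves in one symplectic surface, every germ of a holomorphic function occurs as $F_1$ for some foliation. Here $F_0$ is quadratic, so a change of origin alters $F_1$ only by an affine function. The free energies are therefore not invariants of the classical symplectic neighborhood of a curve, and the quantization in Theorems~\ref{th:main} and~\ref{th:converse} cannot be dispensed with.

\end{document}
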